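\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Gaussian measures in Birkhoff coordinates]{Gaussian measures in Benjamin--Ono Birkhoff coordinates from weighted enumeration of lattice paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

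\begin{abstract}
We prove Tzvetkov's conjecture on the transport of Gaussian measures by the Birkhoff map of the periodic Benjamin--Ono equation. For every $\sigma>0$, the Gaussian measure with Fourier variances $k^{-2\sigma}$ is sent to a measure equivalent to the product Gaussian measure with variances $n^{-2\sigma-1}$, and the density is exactly the one predicted by Liouville's theorem. At $\sigma=\frac12$ this gives the conjectured formula for the Gibbs measure. As a consequence, all of these Gaussian measures are quasi-invariant under the Benjamin--Ono flow and converge to an equilibrium as $t\to\pm\infty$. The proof extends Moll's lattice path expansion of the moments of the Nazarov--Sklyanin Lax operator to moments of fractional order, and estimates the resulting sums by counting ribbon paths.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}\label{SecIntro}

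\noindent The Benjamin--Ono equation
\begin{equation}\label{BO}
\partial_t u=\partial_x\big(|\partial_x|u-u^2\big),\qquad x\in\R/2\pi\mathbb{Z},
\end{equation}
is a model for internal waves in deep water. G\'erard--Kappeler \cite{GK} solved it by a nonlinear Fourier transform $\Phi$, the \textit{Birkhoff map}, and with Topalov \cite{GKT1} they extended $\Phi$ to $H^s$ for all $s>-\frac12$.

\medskip\noindent In probability theory, (\ref{BO}) has been studied through random Fourier series. Tzvetkov \cite{Tz1} constructed its Gibbs measure, Deng \cite{Deng} proved that this measure is invariant, and Deng, Tzvetkov, and Visciglia \cite{TV1,TV2,TV3,DTV} treated the higher conservation laws. Later, Tzvetkov \cite{Tz3} obtained a second family of invariant measures by choosing the Birkhoff coordinates independently at random, and he conjectured how the two families are related.

\medskip\noindent In this paper we prove this conjecture. For Gaussian Fourier series of any regularity above $H^{-1/2}$, we show that
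\begin{enumerate}
\item the Birkhoff coordinates are independent Gaussians up to an explicit density, and
\item the law of the solution of (\ref{BO}) at any time is equivalent to the law of the data.
\end{enumerate}
These are Theorems \ref{Main1} and \ref{Main2}. Our starting point is the method of \textit{ribbon paths}, which Moll \cite{Moll} introduced to study Jack measures on partitions.

\subsection{Birkhoff coordinates}
Write $u=\sum_{k}V_ke^{ikx}$ with $V_0=0$ and $V_{-k}=\overline{V_k}$, and let $\langle f,g\rangle=\int f\bar g\,\frac{dx}{2\pi}$. For $\alpha>0$, let $X^\alpha$ and $h^\alpha$ be the real Hilbert spaces of such $u$, and of complex sequences $\zeta=(\zeta_n)_{n\ge1}$, with norms
\[
|u|_\alpha^2=\sum_{k\ge1}k^{2\alpha-1}|V_k|^2,\qquad |\zeta|_\alpha^2=\sum_{n\ge1}n^{2\alpha}|\zeta_n|^2 .
\]
Thus $X^\alpha$ consists of the real mean-zero elements of $H^{\alpha-1/2}$. Let $\pi_N$ be the projection to frequencies $|k|\le N$, and put $u_N=\pi_Nu$ and $E_N=\pi_NX^\alpha$. Let $\Pi$ be the projection to the Hardy space $L^2_+$ of non-negative frequencies, let $S$ be multiplication by $e^{ix}$, and let $D=-i\partial_x$. The \textit{Lax operator}
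\[
L_uf=Df-\Pi(uf)
\]
is self-adjoint in $L^2_+$ with form domain $H^{1/2}\cap L^2_+$. We use the following results. A summary of the low regularity theory is in \S1--2 of \cite{GT}.

\begin{theorem}\label{Known}\textnormal{[G\'erard--Kappeler \cite{GK}, G\'erard--Kappeler--Topalov \cite{GKT1,GKT2}]} Let $\alpha>0$ and $u\in X^\alpha$.
\begin{enumerate}
\item The spectrum of $L_u$ consists of simple eigenvalues $\lambda_0<\lambda_1<\cdots$, and the actions $\gamma_n=\lambda_n-\lambda_{n-1}-1$ are non-negative. One has $\lambda_n=n-s_n$ with $s_n=\sum_{k>n}\gamma_k$, and
\begin{equation}\label{Product}
H(z):=\langle(L_u-z)^{-1}1,1\rangle=\frac1{\lambda_0-z}\prod_{n\ge1}\frac{\lambda_{n-1}+1-z}{\lambda_n-z}.
\end{equation}
\item There is a unique orthonormal eigenbasis with $\langle f_0,1\rangle>0$ and $\langle f_n,Sf_{n-1}\rangle>0$, and $f_n\in L^2_+$ depends continuously on $u$. For $n\geq 1$, $\langle1,f_n\rangle=0$ if and only if $\gamma_n=0$. Let $\zeta_n(u)$ have modulus $\sqrt{\gamma_n}$ and the argument of $\langle1,f_n\rangle$.
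\item The map $\Phi=(\zeta_n)_{n\ge1}:X^\alpha\to h^\alpha$ is a real analytic diffeomorphism. Both $\Phi$ and $\Phi^{-1}$ are bounded on bounded sets.
\item On $X^{1/2}$ the $L^2$-gradients $\nabla\zeta_n$ lie in $H^1$. For $\{F,G\}=\int(\partial_x\nabla F)\nabla G\,\frac{dx}{2\pi}$ one has $\{\zeta_n,\overline{\zeta_k}\}=-i\delta_{nk}$ and $\{\zeta_n,\zeta_k\}=0$. On $X^{1/2}$ and $X^1$ respectively,
\begin{equation}\label{Traces}
\sum_{k\ge1}|V_k|^2=\sum_{n\ge1}n\gamma_n,\qquad
\sum_{k\ge1}k|V_k|^2-\frac13\int u^3\frac{dx}{2\pi}=\sum_{n\ge1}n^2\gamma_n-\sum_{n\ge0}s_n^2 .
\end{equation}
\item The flow $\Psi_t$ of \textnormal{(\ref{BO})} extends continuously to $X^\alpha$ and multiplies $\zeta_n$ by $e^{it\omega_n}$, where $\omega_n=n^2-2\sum_k\min(n,k)\gamma_k$.
\end{enumerate}
\end{theorem}

\subsection{Gaussian measures}
\begin{definition}
A weight of order $\sigma>0$ is a smooth function $w:[\frac12,\infty)\to(0,\infty)$ such that $\log w(x)/\log x\to2\sigma$ as $x\to\infty$ and $|w^{(j)}(x)|\le C_jx^{-j}w(x)$ for all $j$. Under $\mu_w$ the $(V_k)_{k\geq 1}$, and under $\nu_w$ the $(\zeta_n)_{n\geq 1}$, are independent rotation invariant complex Gaussians with
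\[
\E|V_k|^2=\frac1{w(k)},\qquad \E|\zeta_n|^2=\frac1{n\,w(n)} .
\]
\end{definition}
\noindent The main example is $w(x)=\beta x^{2\sigma}$ with $\beta>0$. The measures $\mu_w$ and $\nu_w$ are carried by $X^\alpha$ and $h^\alpha$ for every $\alpha<\sigma$. By Theorem \ref{Known}(5), $\Phi^{-1}_*\nu_w$ is invariant under $\Psi_t$, as observed in \cite{Tz3}.

\subsection{Problem: Gaussian measures in Birkhoff coordinates}
The conjecture in \S3 of Tzvetkov \cite{Tz3} makes three predictions.

\begin{problem}\label{Problem}
Show that
\begin{enumerate}
\item for suitable Gaussian measures $\nu$ in Birkhoff coordinates, $\Phi^{-1}_*\nu$ is absolutely continuous with respect to a Gaussian measure;
\item the image of the Gibbs measure under $\Phi$ is the limit of the measures $G_N\nu_w$, where $w(x)=x$ and $G_N$ is given by \textnormal{(\ref{GN})} below with $\beta=1$;
\item the measures of \textnormal{\cite{TV1,TV2,TV3,DTV}} arise in a similar way.
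\end{enumerate}
\end{problem}
\noindent In finite dimensions these statements would follow from the fact that symplectic maps preserve volume. Here there is no volume, and $\Phi$ does not respect Fourier truncation.

\subsection{Results: Liouville formula and quasi-invariance}
Let $\cK_A=\{u:|\Phi(u)|_a^2\le A\}$, where $a\in(0,\sigma)$ is the exponent in (\ref{Exponents}) below. These sets are invariant under $\Psi_t$, and their union has full $\mu_w$-measure.

\begin{theorem}\label{Main1}\textnormal{[First Main Result: Liouville Formula]}
Let $w$ be a weight of order $\sigma>0$. The limit
\begin{equation}\label{DefR}
R(u)=\lim_{N\to\infty}\Big(\sum_{n\ge1}n\,w(n)\gamma_n(u_N)-\sum_{k=1}^Nw(k)|V_k|^2\Big)
\end{equation}
exists in $\mu_w$-probability, $e^{|R|}\in L^q(\cK_A,\mu_w)$ for all finite $q$ and $A$, and
\begin{equation}\label{Liouville}
\Phi_*\big(e^{-R}\mu_w\big)=\nu_w .
\end{equation}
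In particular, $\Phi_*\mu_w$ and $\nu_w$ are mutually absolutely continuous.
\end{theorem}

\noindent There is no cutoff and no normalizing constant in (\ref{Liouville}). The theorem solves part (1) of Problem \ref{Problem} at every Sobolev regularity $s>-\frac12$.

For part (2), take $w(x)=\beta x$, put $c_N=\sum_{n\le N}\frac1{\beta n}$, and let $\chi\ge0$ be continuous with compact support. The unnormalized Gibbs measure of \cite{Tz1} is
\begin{equation}\label{Gibbs}
\mu^{\rm Gibbs}=\Big[\lim_{N\to\infty}\chi\Big(\sum_{k=1}^N|V_k|^2-c_N\Big)\exp\Big(\frac\beta3\int u_N^3\frac{dx}{2\pi}\Big)\Big]\mu_w .
\end{equation}

\begin{corollary}\label{CorGibbs}
The functions
\begin{equation}\label{GN}
G_N(\zeta)=\chi\Big(\sum_{n=1}^Nn|\zeta_n|^2-c_N\Big)\exp\Big(\beta\sum_{k=1}^N\Big(\sum_{n=k}^N|\zeta_n|^2\Big)^2\Big)
\end{equation}
converge in $L^q(\nu_w)$ for all $q<\infty$, and their limit $G$ satisfies $\Phi_*\mu^{\rm Gibbs}=G\,\nu_w$.
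\end{corollary}

\begin{theorem}\label{Main2}\textnormal{[Second Main Result: Quasi-Invariance and Equilibrium]}
Let $w$ be a weight of order $\sigma>0$ and put $\widetilde\mu=e^{-R}\mu_w$.
\begin{enumerate}
\item For all $t\in\R$, $(\Psi_t)_*\mu_w=e^{R\circ\Psi_{-t}-R}\mu_w$. For all finite $q$ and $A$, this density is bounded in $L^q(\cK_A,\mu_w)$ uniformly in $t\in\R$.
\item As $t\to\pm\infty$, $(\Psi_t)_*\mu_w$ converges on every Borel set to the invariant probability measure $\E_{\widetilde\mu}[\,e^{R}\,|\,\gamma_1,\gamma_2,\ldots]\,\widetilde\mu$, which is equivalent to $\mu_w$.
\item A finite measure that is absolutely continuous with respect to $\mu_w$ is invariant under the flow if and only if its image under $\Phi$ is $G\nu_w$ for a function $G$ of the actions.
\end{enumerate}
\end{theorem}

\noindent Part (3) applies to the measures of \cite{TV1,TV2,TV3,DTV} and gives a precise form of the last prediction in Problem \ref{Problem}; see \S\ref{SubHigher}.

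\subsection{Lattice paths and moments of fractional order}
In the basis $e^{ijx}$, $L_u$ is the classical Nazarov--Sklyanin matrix \cite{NS}, denoted $L_\bullet(-v;1)$ in \cite{Moll}. Moll expands its moments $\bT_\ell=\langle L_u^\ell1,1\rangle$ over lattice paths with jumps and horizontal steps, and records Wick contractions as pairings between jumps. If one sums out the horizontal steps, each remaining path is weighted by a divided difference of $x^{\ell-2}$ at its heights. This weight still makes sense when $x^{\ell-2}$ is replaced by $w(x)$.

The result is a conserved quantity $\bT$, a moment of order $2\sigma+2$. We compare $\bT$ with $\sum w(k)|V_k|^2$ by counting paths with paired jumps, and with $\sum nw(n)\gamma_n$ by (\ref{Product}). We then integrate by parts against $e^{-\bT}du$ on $E_N$, along the coordinate vector fields of $\Phi$.

\subsection{Organization of the paper}
In \S\ref{SecSzego} we derive the two expansions of $\bT$. In \S\ref{SecRibbon} we estimate the path sums for Gaussian $u$. We prove Theorem \ref{Main1} and Corollary \ref{CorGibbs} in \S\ref{SecProof1}, and Theorem \ref{Main2} in \S\ref{SecProof2}. Earlier work is discussed in \S\ref{SecComments}.

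\section{Szeg\H{o} paths and spectral moments}\label{SecSzego}

\noindent This section is deterministic, and its goal is Theorem \ref{Expansion}. For the rest of the paper we fix
\begin{equation}\label{Exponents}
\delta=\min\Big(\frac\sigma2,\frac14\Big),\qquad a=\sigma-\frac\delta4,\qquad b=\sigma-\frac\delta8,
\end{equation}
so that $\delta<a<b<\sigma$. We also fix an integer $p\ge3$ with $1-(p-1)\delta\le-2a-\delta$. The letters $M$ and $K$ range over $1,2,4,\ldots$. Implicit constants never depend on $M$, $K$, or $N$.

\subsection{Szeg\H{o} paths}
Following \cite{Moll}, a \textit{Szeg\H{o} path} of length $r$ is a sequence $\mathbf j=(j_0,\ldots,j_r)$ of non-negative integers with $j_0=j_r=0$ whose \textit{jumps} $k_i=j_i-j_{i-1}$ are non-zero.

We weight these paths using the Helffer--Sj\"ostrand formula \cite[Ch.~8]{DS}. Let $\psi$ be real, smooth, and supported in $[\frac12,2]$. Our constants depend on $\psi$ only through bounds on finitely many derivatives. Put $\widetilde\psi(x+iy)=\chi_0(y)\sum_{l\le p+2}\psi^{(l)}(x)(iy)^l/l!$, where $\chi_0$ is smooth, supported in $[-1,1]$, and equal to $1$ near $0$. The complex measure
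\[
\vartheta_M=\pi^{-1}\,\bar\partial\big[\widetilde\psi(z/M)\big]\,d\re z\,d\im z
\]
is supported in $\Omega_M=[\frac M2,2M]+i[-M,M]$. With $\rho=M/|\im z|$,
\begin{equation}\label{HSBounds}
\int\rho^{\,p+2}\,d|\vartheta_M|\lesssim M,\qquad \frac1{|j-z|}\lesssim\frac\rho{j+M}\quad(j\ge0,\ z\in\Omega_M).
\end{equation}
If $g$ is holomorphic near $\Omega_M$ and $x\in\R$, the Cauchy--Pompeiu formula gives
\begin{equation}\label{HS}
\int g\,d\vartheta_M=0,\qquad \int\frac{g(z)}{x-z}\,d\vartheta_M=g(x)\psi(x/M),
\end{equation}
where the last expression is read as $0$ if $x\notin\Omega_M$.

\begin{definition}
For $2\le r\le p$, define
\[
m_M(\mathbf j)=\int\prod_{i=1}^{r-1}\frac1{j_i-z}\,d\vartheta_M,\qquad
W_M^r(u_1,\ldots,u_r)=\sum_{\mathbf j}m_M(\mathbf j)\prod_{i=1}^r\widehat{u_i}(k_i),
\]
where the sum is over Szeg\H{o} paths of length $r$. A jump $k$ is large if $|k|\ge M/2r$.
\end{definition}

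\noindent Up to the sign $(-1)^r$, $m_M(\mathbf j)$ is the divided difference of $\psi(\cdot/M)$ at $j_1,\ldots,j_{r-1}$. Reversing paths therefore shows that $W^r_M(u,\ldots,u)$ is real. By (\ref{HSBounds}),
\begin{equation}\label{SymbolBound}
|m_M(\mathbf j)|\lesssim M\prod_{i=1}^{r-1}(j_i+M)^{-1}.
\end{equation}
By (\ref{HS}), $m_M(\mathbf j)=0$ unless the path reaches height $M/2$. Since the path must also come back down, \textit{every path of non-zero weight has at least two large jumps}.

\subsection{Weighted enumeration of Szeg\H{o} paths}
Let $G_u$ be the matrix with entries $(j+M)^{-1/2}V_{j-j'}(j'+M)^{-1/2}$ for $j,j'\ge0$. Let $G_u^+$ be the matrix of their absolute values.

\begin{lemma}\label{StepLemma}
For $0<\alpha<1$, one has $\ M^{-1}\sum_{|k|\le M}|V_k|+\|G^+_u\|_{\ell^2\to\ell^2}\lesssim M^{-\alpha}|u|_\alpha$.
\end{lemma}
\begin{proof}
Cauchy--Schwarz bounds the first term. This term also bounds the norm of the part of $G_u^+$ with $|j-j'|\le M$. The squared Hilbert--Schmidt norm of the other part is
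\[
\sum_{|k|>M}\sum_{j\ge0}\frac{|V_k|^2}{(j+M)(j+|k|+M)}\lesssim\sum_{k>M}\frac{|V_k|^2}{k}\log\Big(2+\frac kM\Big)\lesssim M^{-2\alpha}|u|_\alpha^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{Multilinear}
Suppose $0<\alpha_l'\le\alpha_l$ and $\alpha_l'<1$ for $l=1,\ldots,r$. Then
\[
|W_M^r(u_1,\ldots,u_r)|\lesssim\max_{i<i'}M^{1-\alpha_i-\alpha_{i'}-\sum_{l\ne i,i'}\alpha_l'}\prod_{l=1}^r|u_l|_{\alpha_l}.
\]
\end{lemma}
\begin{proof}
Consider the paths whose first and last large jumps are in positions $i<i'$. Their heights $j_0,\ldots,j_{i-1}$ are below $M/2$, so $j_i+M\ge|k_i|$. Let
\[
v(j)=(j+M)^{-1/2}M^{-(i-1)}\sum\prod_{l\le i}|\widehat{u_l}(k_l)|,
\]
where the sum is over the initial segments $(j_0,\ldots,j_i)$ of such paths with $j_i=j$. By Young's inequality and Lemma \ref{StepLemma},
\[
\|v\|_{\ell^2}\le\Big(\sum_{k\text{ large}}\frac{|\widehat{u_i}(k)|^2}{|k|}\Big)^{1/2}\prod_{l<i}\Big(\frac1M\sum_{|k|\le M}|\widehat{u_l}(k)|\Big)\lesssim M^{-\alpha_i-\sum_{l<i}\alpha'_l}\prod_{l\le i}|u_l|_{\alpha_l}.
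\]
Define and bound $v'$ in the same way from the final segments $(j_{i'-1},\ldots,j_r)$. By (\ref{SymbolBound}), these paths contribute at most a constant times $M\langle G^+_{u_{i'-1}}\cdots G^+_{u_{i+1}}v,v'\rangle$. Now apply Lemma \ref{StepLemma} to each matrix.
\end{proof}

\noindent Let $3\le r\le p$. Take $(\alpha_l,\alpha_l')=(a+\frac12,\delta+\frac12)$ in two slots $l_1\ne l_2$, and $(\alpha_l,\alpha_l')=(a,\delta)$ in the others. For every $i<i'$ the exponent of $M$ is then $-2a-(r-2)\delta$, so
\begin{equation}\label{TwoSlots}
|W_M^r(u_1,\ldots,u_r)|\lesssim M^{-2a-\delta}\,|u_{l_1}|_{a+1/2}\,|u_{l_2}|_{a+1/2}\prod_{l\ne l_1,l_2}|u_l|_a .
\end{equation}

\subsection{Spectral moments from Szeg\H{o} paths}
For $u\in X^{\sigma+1}$ we have $L_u1=-\Pi u$. Define
\begin{equation}\label{DefTM}
\bT_M(u)=\langle\psi(L_u/M)\Pi u,\Pi u\rangle=\sum_{n\ge0}\lambda_n^2\,\psi(\lambda_n/M)\,|\langle1,f_n\rangle|^2 .
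\end{equation}

\begin{proposition}\label{FourierSide}
There is $\cE_M\in C^1(X^a)$, with $|\cE_M|+\|d\cE_M\|\lesssim M^{-2a-\delta}$ on each bounded subset of $X^a$, such that
\[
\bT_M(u)=\sum_{k\ge1}\psi(k/M)|V_k|^2+\sum_{r=3}^pW_M^r(u,\ldots,u)+\cE_M(u).
\]
\end{proposition}
\begin{proof}
Put $\mathsf R_u=(D+M)^{1/2}(L_u-z)^{-1}(D+M)^{1/2}$ and $v=(D+M)^{-1/2}\Pi u$. Then $\|v\|\le|u|_a$, $\mathsf R_u=(\mathsf R_0^{-1}-G_u)^{-1}$, and $\bT_M=\int\langle\mathsf R_uv,v\rangle\,d\vartheta_M$. The identity
\[
\mathsf R_u=\sum_{r=2}^p(\mathsf R_0G_u)^{r-2}\mathsf R_0+(\mathsf R_0G_u)^{p-1}\mathsf R_u
\]
gives the formula with $\cE_M=\int\langle(\mathsf R_0G_u)^{p-1}\mathsf R_uv,v\rangle\,d\vartheta_M$.

On a bounded subset of $X^a$, Lemma \ref{StepLemma} provides $M_0$ with $L_u+M_0\ge\frac12(D+M_0)$. Hence
\[
\|\mathsf R_u\|\le2\sup_{\lambda\ge-M_0}\frac{\lambda+M_0+M}{|\lambda-z|}\lesssim\rho\qquad(z\in\Omega_M).
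\]
Moreover $\|G_h\|\lesssim M^{-\delta}|h|_a$ and $d\mathsf R_u[h]=\mathsf R_uG_h\mathsf R_u$. By (\ref{HSBounds}), $\cE_M$ is $C^1$ and $|\cE_M|+\|d\cE_M\|\lesssim M^{1-(p-1)\delta}\le M^{-2a-\delta}$.
\end{proof}

\subsection{Spectral moments from actions}
By a \textit{real coordinate} we mean one of the functions $\re\zeta_n$, $\im\zeta_n$.

\begin{proposition}\label{ActionSide}
There is a function $B_M$ on $h^a$, depending only on the actions, such that
\[
\bT_M(u)=\sum_{n\ge1}n\,\psi(n/M)\gamma_n+B_M(\Phi(u)).
\]
For each real coordinate $\xi$, the functions $B_M$ and $\partial_\xi B_M$ are continuous, and they are $O(M^{-2a-\delta})$ on each bounded subset of $h^a$.
\end{proposition}
\begin{proof}
By (\ref{Product}) and $\lambda_n=n-s_n$, we have $-zH(z)=e^{\Lambda(z)}$, where $\Lambda=\sum_{n\ge1}\Lambda_n$ and
\[
\Lambda_n(z)=\int_{s_n}^{s_{n-1}}\Big(\frac1{-t-z}-\frac1{n-t-z}\Big)dt .
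\]
By (\ref{HS}) and (\ref{DefTM}), $\bT_M=\int z^2H\,d\vartheta_M=-\int ze^{\Lambda}d\vartheta_M$. Since $|e^\Lambda|=|zH|\le3\rho$ on $\Omega_M$, this integral is a continuous function on all of $h^a$. We use it to define $B_M$ there.

Fix a bounded subset of $h^a$. Split $\Lambda=\Lambda_-+\Lambda_+$ into the terms with $n\le M/4$ and those with $n>M/4$. Then $\Lambda_-$ is holomorphic near $\Omega_M$, and on $\Omega_M$
\[
|\Lambda_-|\lesssim M^{-2}\sum_{n\le M/4}n\gamma_n\lesssim M^{-1-\delta},\qquad|\Lambda_+|\lesssim\frac\rho M\sum_{n>M/4}\gamma_n\lesssim\rho M^{-1-2a},\qquad|e^{\Lambda_+}|\lesssim\rho .
\]
Since $|e^y-1-y|\le|y|^2\max(1,|e^y|)$ for $y\in\C$,
\[
e^\Lambda-\Lambda-\big(e^{\Lambda_-}-\Lambda_-\big)=\big(e^{\Lambda_-}-1\big)\Lambda_++e^{\Lambda_-}\big(e^{\Lambda_+}-1-\Lambda_+\big)=O\big(\rho^3M^{-2-2a-\delta}\big).
\]
The holomorphic term $e^{\Lambda_-}-\Lambda_-$ does not contribute to the integral. Therefore
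\[
\bT_M=\sum_{n\ge1}\int_{s_n}^{s_{n-1}}(n-t)\,\psi\Big(\frac{n-t}M\Big)dt+O(M^{-2a-\delta}).
\]
The derivative of $x\psi(x/M)$ is bounded uniformly in $M$. Replacing $n-t$ by $n$ thus costs $O(\sum_{n\ge M/2}\gamma_ns_{n-1})=O(M^{-4a})$. This proves the bound on $B_M$.

Increasing $\gamma_n$ lowers $\lambda_0,\ldots,\lambda_{n-1}$ at unit speed and fixes the other eigenvalues, so
\[
\partial_{\gamma_n}\Lambda=\sum_{j<n}\frac1{(\lambda_j-z)(\lambda_j+1-z)} .
\]
This is at most $n\rho^2M^{-2}$ in modulus. Hence, for each $M$, $\partial_{\gamma_n}B_M$ is continuous and bounded on bounded sets. If $M\ge4n$, then $\psi(n/M)=0$, and $\partial_{\gamma_n}\Lambda$ is holomorphic and $O(nM^{-2})$ near $\Omega_M$. In that case
\[
\partial_{\gamma_n}B_M=-\int z\,(\partial_{\gamma_n}\Lambda)\,e^{\Lambda_-}\big(e^{\Lambda_+}-1\big)d\vartheta_M=O(nM^{-1-2a}).
\]
Finally, $\partial_\xi=2\xi\,\partial_{\gamma_n}$ on functions of the actions when $\xi=\re\zeta_n$ or $\im\zeta_n$.
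\end{proof}

\subsection{Moments of fractional order}
Fix a smooth $\eta\ge0$ supported in $[\frac12,2]$ with $\sum_M\eta(x/M)=1$ for $x\ge1$. Call a real smooth function $\varphi$ on $[\frac12,\infty)$ a \textit{symbol} if
\begin{equation}\label{SymbolClass}
|\varphi^{(j)}(x)|\le C_j\,x^{2\sigma+\delta/4-j}\qquad(j\ge0).
\end{equation}
Every weight of order $\sigma$ is a symbol. The next statement is the main technical result of the paper.

\begin{theorem}\label{Expansion}
For every symbol $\varphi$ there is $\bT\in C^1(X^{\sigma+1})$ with the two expansions
\begin{equation}\label{TwoExpansions}
\bT(u)=\sum_{k\ge1}\varphi(k)|V_k|^2+\cP(u)+\cE(u)=\sum_{n\ge1}n\varphi(n)\gamma_n+B(\Phi(u)).
\end{equation}
Here:
\begin{enumerate}
\item $\cP$ is a continuous polynomial on $X^{a+1/2}$, and $|d^2\cP(u)[h,h]|\lesssim(1+|u|_a)^{p}|h|^2_{a+1/2}$;
\item $\cE\in C^1(X^a)$, and $\cE$ and $d\cE$ are bounded on bounded sets;
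\item $B$ depends only on the actions, and $B$ and each $\partial_\xi B$ are continuous on $h^a$ and bounded on bounded sets.
\end{enumerate}
The bounds depend on $\varphi$ only through the constants in \textnormal{(\ref{SymbolClass})}.
\end{theorem}
\begin{proof}
At scale $M$ take $\psi(x)=M^{-2\sigma-\delta/4}\varphi(Mx)\eta(x)$. The derivatives of these functions are bounded uniformly in $M$. Multiply Propositions \ref{FourierSide} and \ref{ActionSide} by $M^{2\sigma+\delta/4}$ and sum over $M$. In particular,
\begin{equation}\label{DefP}
\bT=\sum_MM^{2\sigma+\delta/4}\,\bT_M,\qquad\cP(u)=\sum_MM^{2\sigma+\delta/4}\sum_{r=3}^pW_M^r(u,\ldots,u).
\end{equation}
Since $M^{2\sigma+\delta/4}M^{-2a-\delta}=M^{-\delta/4}$ is summable, the claims follow from these propositions and (\ref{TwoSlots}).
\end{proof}

\section{Ribbon paths and Gaussian potentials}\label{SecRibbon}

\noindent A sample of $\mu_w$ lies in $X^a$ but not in $X^{a+1/2}$, so $\cP$ must be defined probabilistically. In this section, a \textit{Gaussian series} is a real mean-zero Fourier series whose coefficients with $k\ge1$ are independent, non-degenerate, rotation invariant complex Gaussians.

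\subsection{Weighted enumeration of ribbon paths}
By Wick's formula, the second moment of a sum over paths is a sum over two paths together with a pairing of their jumps, in which paired jumps are opposite. These are the ribbon paths on two sites of \cite{Moll}, with two changes: every jump is paired, and there is no condition on the order of paired jumps.

\begin{lemma}\label{RibbonLemma}
Let $3\le r\le p$. Let each of $u_1,\ldots,u_r$ be one of two independent Gaussian series with variances $O(k^{-2a})$. Uniformly over finite sets $\Gamma$ of Szeg\H{o} paths of length $r$,
\begin{equation}\label{RibbonBound}
\E\Big|\sum_{\mathbf j\in\Gamma}m_M(\mathbf j)\prod_{i=1}^r\widehat{u_i}(k_i)\Big|^2\lesssim M^{-4a-2\delta}.
\end{equation}
For fixed $M$, the left side tends to $0$ as $N\to\infty$, uniformly over those $\Gamma$ in which every path has a jump with $|k_i|>N$.
\end{lemma}
\begin{proof}
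We have $(j_{i-1}+M)(j_i+M)\ge M(M+|k_i|)$. Taking the product over $i$ and using (\ref{SymbolBound}),
\[
|m_M(\mathbf j)|\lesssim M^2\prod_{i=1}^r\big(M(M+|k_i|)\big)^{-1/2}.
\]
Fix one of the finitely many pairings of the $2r$ jump positions. The two paths are then determined by $r$ non-zero integers $\kappa_1,\ldots,\kappa_r$, one for each pair. Their contribution is at most a constant times
\[
M^4\prod_{l=1}^rq(\kappa_l),\qquad\text{where}\quad q(k)=\frac{|k|^{-2a}}{M(M+|k|)} .
\]
Since $\delta<\min(a,\frac12)$,
\[
\sum_{k\ne0}q(k)\lesssim M^{-1-2\delta},\qquad\sum_{k\text{ large}}q(k)\lesssim M^{-1-2a},\qquad\sup_{k\text{ large}}q(k)\lesssim M^{-2-2a}.
\]
The two paths have at least four large jumps in total, so at least two of the $\kappa_l$ are large.

If $r\ge4$, summing freely over the $\kappa_l$ gives $M^4M^{-2-4a}M^{-(r-2)(1+2\delta)}\le M^{-4a-4\delta}$.

If $r=3$, two jumps of the same path cannot be paired, since its third jump would then vanish. Thus the $\kappa_l$ may be taken to be the three jumps of the first path, and they sum to zero. One large $\kappa_l$ is determined by the other two, which gives $M^4M^{-2-2a}M^{-1-2a}M^{-1-2\delta}=M^{-4a-2\delta}$.

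The last assertion holds because $q$ is summable.
\end{proof}

\subsection{Exponential moments from ribbon paths}
Let $\cD(u)$ denote the norm of the linear functional $d\cP(u)$ on $X^{a+1/2}$.

\begin{proposition}\label{Tails}
Let $\varphi$ be a symbol, and let $u$ be a Gaussian series with $\E|V_k|^2\le C_*k^{-2b}$.
\begin{enumerate}
\item $\cP(u_N)$ converges in $L^2$, and $\E\,\cP(u_N)^2+\E\,\cD(u_N)^2\le C$ for all $N$.
\item For all $N$ and $t\ge0$, $\ \mathbb P\big(|u_N|_a\le A,\ |\cP(u_N)|>t\big)\le C\exp(-c\,t^{1+\delta/4})$.
\end{enumerate}
The constants $C,c>0$ depend only on $\sigma$, $A$, $C_*$, and the constants in \textnormal{(\ref{SymbolClass})}.
\end{proposition}
\begin{proof}
By (\ref{RibbonBound}), the term of scale $M$ in $\cP(u_N)$ has $L^2$ norm $O(M^{-\delta/4})$. By the last assertion of Lemma \ref{RibbonLemma}, this term is Cauchy in $N$. This proves the claims about $\cP(u_N)$.

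Let $u'$ be an independent Gaussian series with variances $k^{-2a}$. Then $d\cP(u_N)[u']$ involves only the frequencies $|k|\le pN$ of $u'$, and its conditional variance given $u$ is $\frac12\cD(u_N)^2$. Lemma \ref{RibbonLemma}, with $u'$ in one slot, completes the proof of (1).

For (2), note that $\E|u|_a^2\lesssim1$ because $a<b$. By (1), there is $C_0$ independent of $N$ such that $u_N$ lies in
\[
\mathcal G=\{g\in E_N:\ |g|_a+|\cP(g)|+\cD(g)\le C_0\}
\]
with probability at least $\frac12$. The Cameron--Martin norm of $u_N$ dominates a multiple of $|\cdot|_{b+1/2}$. By Gaussian isoperimetry \cite{Borell}, outside an event of probability $e^{-cy^2}$ we can write $u_N=g+h$ with $g\in\mathcal G$ and $|h|_{b+1/2}\le y$.

If also $|u_N|_a\le A$, then $|h|_a\le A+C_0$. Interpolation gives $|h|_{a+1/2}\lesssim y^\theta$ with $\theta=(1+\delta/4)^{-1}$. By Taylor's formula at $g$ and Theorem \ref{Expansion}(1),
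\[
|\cP(u_N)|\le C_0+C_0|h|_{a+1/2}+C|h|_{a+1/2}^2\lesssim1+y^{2\theta}.
\]
For large $t$, choose $y^{2\theta}$ to be a small multiple of $t$.
\end{proof}

\section{Liouville formula for the Birkhoff map}\label{SecProof1}

\noindent We prove Theorem \ref{Main1} in \S\ref{SubProof1} and apply it to the Gibbs measure in \S\ref{SubGibbs}. Write $\mu=\mu_w$ and $\nu=\nu_w$.

\subsection{Proof of first main result}\label{SubProof1}
The proof has seven steps.

\subsubsection{\textbf{Step 1: The density exists}}
Apply Theorem \ref{Expansion} and Proposition \ref{Tails} with $\varphi=w$. Put $\widetilde R_N=\cP(u_N)+\cE(u_N)$. Almost surely $u_N\to u$ in $X^a$, so $\widetilde R_N$ converges in probability to a limit $\widetilde R$. Moreover, for all finite $q$ and $A$,
\begin{equation}\label{UI}
\sup_N\E_\mu\big[e^{q|\widetilde R_N|};\ |u_N|_a\le A\big]<\infty .
\end{equation}
By (\ref{TwoExpansions}), the limit (\ref{DefR}) exists and equals $R=\widetilde R-B\circ\Phi$. The set $\cK_A$ is bounded in $X^a$, so Fatou's lemma gives $e^{|R|}\in L^q(\cK_A,\mu)$. Define a measure on $h^a$ by
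\[
\mathfrak m=\Phi_*\big(e^{-\widetilde R}\mu\big).
\]
It is finite on bounded sets. It remains to prove that $e^B\mathfrak m=\nu$.

We will also need that $\mathfrak m\{\zeta_n=0\}=0$. For every $u$, the set $\bigcup_N(u+E_N)$ is dense in $X^a$. Hence there is $N$ such that the analytic function $\gamma_n$ does not vanish identically on $u+E_N$. Its zero set in that affine space is then Lebesgue null. Fubini's theorem and a countable union over $N$ give $\mu\{\gamma_n=0\}=0$.

\subsubsection{\textbf{Step 2: Coordinate vector fields}}
Fix $n$. To $\xi=\re\zeta_n$ associate the vector field $Y=-2\partial_x\nabla\im\zeta_n$, and to $\xi=\im\zeta_n$ associate $Y=2\partial_x\nabla\re\zeta_n$. By Theorem \ref{Known}(4), $d\Phi[Y]$ is the unit vector in the direction $\xi$. For $u\in E_N$, Theorem \ref{Known}(3) then shows that $Y(u)\in X^{\sigma+1}$, and (\ref{TwoExpansions}) gives
\begin{equation}\label{Drift}
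d\bT(u)[Y]=U_\xi(\Phi(u)),\qquad U_\xi:=2nw(n)\,\xi+\partial_\xi B .
\end{equation}
The field $\pi_NY$ on $E_N$ is a constant antisymmetric matrix applied to the gradient of a smooth function. It is therefore divergence free.

Let $\mathcal A=\{u\in X^a:|u|_a\le A,\ \gamma_n\ge1/A\}$. In Steps 2--4, constants may depend on $n$ and $A$.

\begin{lemma}\label{GradientLemma}
For $u\in E_N\cap\mathcal A$, the field $Y(u)$ is a linear combination of a bounded number of functions $\partial_x(f\bar g)$, with bounded coefficients. Each factor $f$, and likewise each $g$, lies in $L^2_+$ and satisfies
\begin{equation}\label{Factors}
\|f\|_{H^{a+1/2}}+\|L_uf\|_{H^{a+1/2}}\lesssim1 .
\end{equation}
\end{lemma}
\begin{proof}
Let $Q_j$ be the inverse of $L_u-\lambda_j$ on $f_j^\perp$, extended by $Q_jf_j=0$. It is self-adjoint with norm at most $1$. Denote by a dot the derivative in a smooth real direction $h$. First order perturbation theory gives
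\[
\dot\lambda_j=-\langle hf_j,f_j\rangle,\qquad\dot f_j=Q_j\Pi(hf_j)+i\theta_jf_j
\]
with $\theta_j$ real. The normalization in Theorem \ref{Known}(2) determines the $\theta_j$:
\begin{align*}
\theta_0\langle f_0,1\rangle&=-\im\langle hf_0,Q_01\rangle,\\
(\theta_j-\theta_{j-1})\langle f_j,Sf_{j-1}\rangle&=-\im\big(\langle hf_j,Q_jSf_{j-1}\rangle+\langle Q_{j-1}S^*f_j,hf_{j-1}\rangle\big).
\end{align*}
Now differentiate $\zeta_n=\sqrt{\gamma_n}\,\langle1,f_n\rangle/|\langle1,f_n\rangle|$. This expresses $Y$ in the stated form, with factors among
\[
f_j,\qquad Q_j1,\qquad Q_jSf_{j-1},\qquad Q_{j-1}S^*f_j\qquad(j\le n).
\]
The only denominators are powers of $\gamma_n$, $|\langle1,f_n\rangle|$, $\langle f_0,1\rangle$, and $\langle f_j,Sf_{j-1}\rangle$. These are continuous on $X^{a/2}$ and positive on its compact subset $\mathcal A$. Hence the coefficients are bounded, and so are $\lambda_0,\ldots,\lambda_n$.

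To prove (\ref{Factors}), put $s=a-\frac12$ and choose $t$ with $\max(\frac12,|s|)<t<s+1$. Multiplication is bounded from $H^s\times H^t$ to $H^s$. If $f$ is smooth and $(L_u-\lambda_j)f=F$, it follows that $\|f\|_{H^{s+1}}\lesssim\|F\|_{H^s}+\|f\|_{H^t}$. By interpolation,
\[
\|f\|_{H^{s+1}}\lesssim\|F\|_{H^s}+\|f\|_{L^2}.
\]
All our factors are smooth, because $u$ is, and they have $L^2$ norm at most $1$. Apply the last inequality first to the $f_j$, for which $F=0$. For the other factors, $F$ is a bounded combination of $1$, the $f_j$, and their shifts, so $F$ is bounded in $H^{s+1}$. Thus $f$ and $L_uf=\lambda_jf+F$ are bounded in $H^{s+1}$.
\end{proof}

\subsubsection{\textbf{Step 3: The coordinate vector fields are almost tangent to $E_N$}}
The next lemma gains half a derivative on the part of $Y$ that points out of $E_N$.

\begin{lemma}\label{Tangent}
There are random variables $\varepsilon_N$, tending to $0$ in $L^q(\mu)$ for all $q<\infty$, such that
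\[
|Y(u_N)|_a\lesssim1,\qquad|(1-\pi_N)Y(u_N)|_{a+1/2}\lesssim\varepsilon_N\qquad\text{whenever }u_N\in\mathcal A .
\]
\end{lemma}
\begin{proof}
The first bound follows from Lemma \ref{GradientLemma}, since $H^{a+1/2}$ is an algebra.

For the second, write $F_{>N}$ for the part of $F$ with frequencies $k>N$. Let $f,g$ be factors from Lemma \ref{GradientLemma}. The $k$th Fourier coefficient of $f\bar g$ is $\sum_{j\ge0}\widehat f(k+j)\overline{\widehat g(j)}$, and $\|\widehat g\|_{\ell^1}\lesssim1$. Using $Df=\Pi(u_Nf)+L_{u_N}f$ and (\ref{Factors}), we get
\[
\|(f\bar g)_{>N}\|_{H^{a+1}}\lesssim\|f_{>N}\|_{H^{a+1}}\lesssim\|(u_Nf)_{>N}\|_{H^a}+N^{-1/2}.
\]
Frequencies $k<-N$ are treated by exchanging $f$ and $g$.

The part of $f$ with frequencies in $[K-1,2K-1)$ has $L^2$ norm $O(K^{-a-1/2})$. It contributes to $(u_Nf)_{>N}$ only through its product with
\[
u^{N,K}=\sum_{|k|\le N,\ k>N-2K}V_ke^{ikx},
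\]
and this product has no frequency above $N+2K$. The second bound therefore holds with
\[
\varepsilon_N=N^{-1/2}+\sum_K(N+K)^aK^{-a-1/2}\|u^{N,K}\|_{L^\infty}.
\]
The standard deviation of $u^{N,K}(x)$ is $O(K^{1/2}N^{-b})$ if $K\le N/4$, and it is $O(N^{1/2-\delta})$ for all $K$. Bernstein's inequality $\|u^{N,K}\|_{L^\infty}\lesssim N^{1/q}\|u^{N,K}\|_{L^q}$ now gives
\[
\|\varepsilon_N\|_{L^q(\mu)}\lesssim N^{-1/2}+N^{1/q}\big(N^{a-b}+N^{-\delta}\big).
\]
This tends to $0$ for all large $q$, which suffices.
\end{proof}

\subsubsection{\textbf{Step 4: Integration by parts}}
Let $F$ be a $C^1$ function of finitely many $\zeta_j$, bounded together with its gradient, which vanishes when $|\zeta_n|^2<1/A$. Let $\chi_1$ be smooth with compact support in $(-A^2,A^2)$. Below, $\chi_1$ and $\chi_1'$ are evaluated at the squared $X^a$ norm of the potential.

Since $\pi_NY$ is divergence free, the Lebesgue integral of $d\big(\chi_1\cdot(F\circ\Phi)\,e^{-\bT}\big)[\pi_NY]$ over $E_N$ vanishes. By (\ref{TwoExpansions}), $e^{-\bT}du$ is a multiple of $e^{-\widetilde R_N}$ times the law of $u_N$. Write $\pi_NY=Y-Y^\perp$. On $E_N\cap\mathcal A$, the three derivatives that occur are as follows.
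\begin{itemize}
\item By Lemma \ref{Tangent}, $|d\chi_1[\pi_NY]|\lesssim|\chi_1'|$.
\item Each $d\zeta_j$ is continuous on $X^{a/2}$, hence bounded on $\mathcal A$. Therefore $d(F\circ\Phi)[\pi_NY]=\partial_\xi F+O(\varepsilon_N)$, with a constant depending on $F$.
\item At a point of $E_N$, the derivative of $\sum w(k)|V_k|^2$ in the direction $Y^\perp$ is zero. By (\ref{Drift}), Theorem \ref{Expansion}, and Lemma \ref{Tangent},
\[
d\bT[\pi_NY]=U_\xi-d\cP[Y^\perp]-d\cE[Y^\perp]=U_\xi+O\big((1+\cD(u_N))\varepsilon_N\big).
\]
\end{itemize}
By H\"older's inequality, (\ref{UI}), and Proposition \ref{Tails}(1), the terms containing $\varepsilon_N$ contribute $o(1)$. The other terms are bounded continuous functions on $X^a$ with bounded support, so (\ref{UI}) lets us pass to the limit. We obtain
\begin{equation}\label{IBPInequality}
\Big|\int\chi_1\,(\partial_\xi F-FU_\xi)\,d\mathfrak m\Big|\le C\int|\chi_1'|\,|F|\,d\mathfrak m,
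\end{equation}
where $C$ does not depend on $F$.

Let $d\ge n$, and write $\zeta=(\zeta',\tau)$ with $\zeta'\in\C^d$ and $\tau=(\zeta_j)_{j>d}$. Take $F=F_1(\zeta')F_2(\tau)$ with $F_1\in C_c^1((\C\setminus\{0\})^d)$, and take $A$ large enough for $F_1$. For any finite Borel measure in $\tau$, smooth compactly supported functions of finitely many coordinates are dense in $L^1$. Hence (\ref{IBPInequality}) extends to all bounded Borel $F_2$.

If $F_2$ has bounded support, then $F\circ\Phi$ has bounded support in $X^a$. We may then choose $A$ and $\chi_1$ so that $\chi_1=1$ and $\chi_1'=0$ on that support. For all such $F_1$ and $F_2$, and every real coordinate $\xi$ of $\zeta'$, we conclude that
\begin{equation}\label{IBP}
\int\big(\partial_\xi F_1-F_1U_\xi\big)F_2\,d\mathfrak m=0 .
\end{equation}

\subsubsection{\textbf{Step 5: The conditional laws are Gaussian}}
Disintegrate $\mathfrak m$ into measures $\mathfrak m_\tau$ on $\C^d$ over the law of $\tau$ under $\Phi_*\mu$. By Step 1, for almost every $\tau$ the measure $\mathfrak m_\tau$ is locally finite and is carried by the connected open set $(\C\setminus\{0\})^d$.

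Apply (\ref{IBP}) to a countable dense family of functions $F_1$. For almost every $\tau$, this gives $\int(\partial_\xi F_1-F_1U_\xi)\,d\mathfrak m_\tau=0$ for all $F_1$ and $\xi$. We have $U_\xi=\partial_\xi U^\tau$ for the $C^1$ function
\[
U^\tau(\zeta')=\sum_{n\le d}nw(n)|\zeta_n|^2+B(\zeta',\tau).
\]
Replacing $F_1$ by $F_1e^{U^\tau}$ shows that $e^{U^\tau}\mathfrak m_\tau$ has zero distributional gradient. It is therefore a multiple of Lebesgue measure. Consequently, for every $d$ there is a $\sigma$-finite measure $\mathfrak n_d$ with
\begin{equation}\label{Factorization}
e^B\mathfrak m=\nu_{\le d}\otimes\mathfrak n_d,
\end{equation}
where $\nu_{\le d}$ is the law of $\zeta'$ under $\nu$.

\subsubsection{\textbf{Step 6: The measure is Gaussian up to a constant}}
We do not yet know that $e^B\mathfrak m$ is finite, so we work on the ball $\mathcal B_A=\{|\zeta|_a^2\le A\}$. Take $A$ so large that $\nu(\mathcal B_A)>0$ and $\mathfrak m(\mathcal B_A)>0$. Let $O$ be a Borel set depending on finitely many coordinates. Put
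\[
p_d(y)=\nu\Big(O\ \Big|\ \sum_{n\le d}n^{2a}|\zeta_n|^2\le y\Big)\quad(y>0),\qquad p_d(0)=0 .
\]
For large $d$, (\ref{Factorization}) gives
\[
\int_{O\cap\mathcal B_A}e^Bd\mathfrak m=\int_{\mathcal B_A}p_d\Big(A-\sum_{n>d}n^{2a}|\zeta_n|^2\Big)e^Bd\mathfrak m .
\]
As $d\to\infty$, the argument of $p_d$ tends to $A$ at every point. Since $\nu\{|\zeta|_a^2=A\}=0$, the value of $p_d$ tends to $\nu(O\,|\,\mathcal B_A)$. The measure $e^B\mathfrak m$ is finite on $\mathcal B_A$, so dominated convergence shows that it is a positive multiple of $\nu$ there. The balls are nested, so this multiple $Z$ does not depend on $A$. Thus
\begin{equation}\label{UpToZ}
\Phi_*(e^{-R}\mu)=Z\nu,\qquad0<Z<\infty .
\end{equation}

\subsubsection{\textbf{Step 7: The constant is $1$}}
We change finitely many variances so as to approach $u=0$. For $J$ a power of $2$, let
\[
w_J(x)=w(J)+\big(w(x)-w(J)\big)\sum_{M\ge J}\eta(x/M).
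\]
Then $w_J(k)=w(k)$ for $k\ge J$, and $w_J(k)\gtrsim\max(k,J)^{2b}$ uniformly in $J$. Define $\mu_J,\nu_J,R_J$ from $w_J$ as $\mu,\nu,R$ were defined from $w$. With $\Delta_k=w_J(k)-w(k)$ and $C_J=\prod_kw_J(k)/w(k)$,
\[
\frac{d\mu_J}{d\mu}=C_Je^{-\sum\Delta_k|V_k|^2},\qquad\frac{d\nu_J}{d\nu}=C_Je^{-\sum\Delta_nn\gamma_n},\qquad R_J=R+\sum_n\Delta_n\big(n\gamma_n-|V_n|^2\big).
\]
Hence (\ref{UpToZ}) holds for $\mu_J,\nu_J,R_J$ with the same $Z$. In particular,
\begin{equation}\label{SameZ}
\int_{\cK_1}e^{-R_J}d\mu_J=Z\,\nu_J(\mathcal B_1).
\end{equation}
We have $\E_{\mu_J}|u|_a^2=\E_{\nu_J}|\zeta|_a^2\lesssim J^{2a-2b}$ and $\Phi(0)=0$. Therefore $\mu_J(\cK_1)$ and $\nu_J(\mathcal B_1)$ tend to $1$.

By the first identity in (\ref{Traces}), the constant $w(J)$ does not contribute to $R_J$. Thus $J^{\delta/8}R_J$ is the limit (\ref{DefR}) for $\varphi_J=J^{\delta/8}(w_J-w(J))$. These functions satisfy (\ref{SymbolClass}) uniformly in $J$. By Theorem \ref{Expansion} and Proposition \ref{Tails},
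\[
\sup_J\int_{\cK_1}\exp\big(J^{\delta/8}|R_J|\big)\,d\mu_J<\infty .
\]
The left side of (\ref{SameZ}) therefore tends to $1$. Hence $Z=1$, and Theorem \ref{Main1} is proved. \qed

\subsection{Example: the Gibbs measure}\label{SubGibbs}
We prove Corollary \ref{CorGibbs}. Here $w(x)=\beta x$, $\sigma=\frac12$, and $a=\frac7{16}$.

\subsubsection{The interaction}
Since $s_n\le(n+1)^{-2a}|\zeta|_a^2$ and $4a>1$, the function $\sum_ns_n^2$ is continuous on $h^a$. The second identity in (\ref{Traces}), applied to $u_N$, gives
\begin{equation}\label{Interaction}
\lim_{N\to\infty}\frac\beta3\int u_N^3\frac{dx}{2\pi}=\beta\sum_{n\ge0}s_n^2-R\qquad\text{in $\mu$-probability.}
\end{equation}

\subsubsection{The renormalized mass}
The series
\[
\mathcal M=\sum_{k\ge1}\Big(|V_k|^2-\frac1{\beta k}\Big),\qquad\mathcal M'=\sum_{n\ge1}\Big(n|\zeta_n|^2-\frac1{\beta n}\Big)
\]
have independent centered terms under $\mu$ and $\nu$ respectively. They converge almost surely and in $L^2$. We claim that $\mathcal M=\mathcal M'\circ\Phi$ almost surely.

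Take $\psi=\eta$. Lemma \ref{Multilinear}, with all exponents equal to $a$, gives $W^r_M(u,\ldots,u)=O(M^{1-3a})$ for $r\ge3$ on bounded subsets of $X^a$. For smooth $u$ in such a set, Propositions \ref{FourierSide} and \ref{ActionSide} then give
\[
\sum_n\eta(n/M)\big(n\gamma_n-|V_n|^2\big)=O(M^{-5/16}).
\]
By (\ref{Traces}), the sum of the left side over all $M$ is zero. With $\eta_J(n)=\sum_{M\le J}\eta(n/M)$, it follows that
\[
\sum_n\eta_J(n)\big(n\gamma_n-|V_n|^2\big)=O(J^{-5/16}).
\]
This sum is finite, so the bound extends by continuity to every $u\in X^a$. Inserting the factors $\eta_J$ into the series $\mathcal M$ and $\mathcal M'$ and letting $J\to\infty$ gives the same $L^2$ limits. Since $\Phi_*\mu$ and $\nu$ are equivalent, the claim follows.

Combining the claim with (\ref{Liouville}), (\ref{Gibbs}), and (\ref{Interaction}), we obtain
\[
\Phi_*\mu^{\rm Gibbs}=G\,\nu,\qquad G=\chi(\mathcal M')\exp\Big(\beta\sum_{n\ge0}s_n^2\Big).
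\]

\subsubsection{Convergence of the densities}
Almost surely $G_N\to G$, so it suffices to bound $G_N$ in every $L^q(\nu)$. The exponent in (\ref{GN}) is
\[
\beta\sum_{k,l\le N}\min(k,l)\gamma_k\gamma_l\le\beta\Big(\sum_{n\le N}\sqrt n\,\gamma_n\Big)^2 .
\]
The variables $\beta n^2\gamma_n$ are independent standard exponentials. By the exponential Chebyshev inequality, for each $J\ge1$ the bounds
\[
\sum_{J<n\le N}\Big(n\gamma_n-\frac1{\beta n}\Big)\ge-1,\qquad\sum_{n>J}\sqrt n\,\gamma_n\le1+\frac4\beta
\]
hold outside an event of probability $2e^{-cJ}$. If they hold and $G_N\ne0$, then the cutoff $\chi$ forces $\sum_{n\le\min(J,N)}n\gamma_n\le c_J+C$. Hence $\nu\{G_N>C\exp(C\log^2(2J))\}\le2e^{-cJ}$ uniformly in $N$. This bounds all moments of $G_N$. \qed

\section{Quasi-invariance of Gaussian measures}\label{SecProof2}

\subsection{Proof of second main result}
Write $\zeta_n=\sqrt{\gamma_n}e^{i\phi_n}$. Under $\nu$, the angles $\phi_n$ are independent, uniform, and independent of the actions. The flow translates the angles by functions of the actions. By (\ref{Liouville}), $\widetilde\mu=e^{-R}\mu$ is therefore an invariant probability measure.

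\subsubsection{\textbf{Step 1: The transported density}}
Since $\mu=e^R\widetilde\mu$, we have $(\Psi_t)_*\mu=e^{R\circ\Psi_{-t}}\widetilde\mu=e^{R\circ\Psi_{-t}-R}\mu$. By Cauchy--Schwarz and the invariance of $\cK_A$ and $\widetilde\mu$,
\[
\int_{\cK_A}e^{q(R\circ\Psi_{-t}-R)}d\mu\le\Big(\int_{\cK_A}e^{2qR}d\widetilde\mu\Big)^{1/2}\Big(\int_{\cK_A}e^{-2(q-1)R}d\widetilde\mu\Big)^{1/2}.
\]
The right side is independent of $t$ and is finite by Theorem \ref{Main1}. This proves (1).

\subsubsection{\textbf{Step 2: Phase mixing}}
We claim that for $F\in L^1(\widetilde\mu)$ and $F'\in L^\infty(\widetilde\mu)$,
\begin{equation}\label{Mixing}
\int F\cdot(F'\circ\Psi_t)\,d\widetilde\mu\longrightarrow\int\E_{\widetilde\mu}[F\,|\,\gamma]\,F'\,d\widetilde\mu\qquad(t\to\pm\infty).
\end{equation}
By truncation of $F$ and then density in $L^2$, it suffices to treat $F=F_0(\gamma)e^{-im\cdot\phi}$ and $F'=F_0'(\gamma)e^{im'\cdot\phi}$. Here $F_0,F_0'$ are bounded, and $m,m'$ are finitely supported integer vectors. The two sides of (\ref{Mixing}) agree for all $t$ unless $m=m'\ne0$.

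In that case the left side is $\int F_0F_0'\,e^{it\,m\cdot\omega}d\widetilde\mu$. The phase $m\cdot\omega$ is affine in $\gamma_k$, with slope $-2\sum_nm_n\min(n,k)$. The matrices $(\min(n,k))_{n,k\le d}$ are invertible, so this slope is non-zero for some $k$. The Riemann--Lebesgue lemma in the variable $\gamma_k$, followed by dominated convergence, proves (\ref{Mixing}).

Taking $F=e^R$ and $F'$ an indicator function gives (2). If $F\widetilde\mu$ is invariant, then (\ref{Mixing}) gives $F=\E_{\widetilde\mu}[F\,|\,\gamma]$. Conversely, functions of the actions are conserved. This proves (3), and with it Theorem \ref{Main2}. \qed

\subsection{Example: higher conservation laws}\label{SubHigher}
Let $\ell\ge3$ be an integer and $w(x)=\beta x^{\ell-2}$. The invariant measures of \cite{TV1,TV2,TV3,DTV} are finite and absolutely continuous with respect to measures $\mu_w$ of this form. By Theorem \ref{Main2}(3), their images under $\Phi$ are product Gaussian measures multiplied by functions of the actions, as in (\ref{GN}).

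For the Nazarov--Sklyanin conservation law $\langle L_u^\ell1,1\rangle$, the density can be read off. By (\ref{DefTM}) and (\ref{DefP}), $\beta\langle L_u^\ell1,1\rangle-\bT$ is a sum over the eigenvalues below $1$. This sum is continuous on $X^a$, and by (\ref{Product}) it depends only on the actions. Hence $\langle L_u^\ell1,1\rangle-\sum n^{\ell-1}\gamma_n$ extends to a continuous function $B^{(\ell)}$ of the actions on $h^a$. Formula (\ref{Liouville}) becomes
\[
\Phi_*\Big[\exp\Big(-\beta\lim_{N\to\infty}\Big(\langle L_{u_N}^\ell1,1\rangle-\sum_{k=1}^Nk^{\ell-2}|V_k|^2\Big)\Big)\mu_w\Big]=e^{-\beta B^{(\ell)}}\nu_w .
\]
We have not rewritten the particular cutoff functions of \cite{TV1} explicitly in terms of the actions.

\section{Comments and comparison with previous results}\label{SecComments}

\subsection{Invariant measures}
The constructions in \cite{Tz1,Deng,TV1,TV2,TV3,DTV} use polynomial conservation laws, and so they concern $\sigma\in\{\frac12,1,\frac32,\ldots\}$. The measures in \cite{Tz3} exist at every regularity above $H^{-1/2}$, but their relation to Gaussian Fourier series was left as a conjecture. Theorem \ref{Main1} joins the two families. The closest analogue that we know is the description by McKean--Vaninsky \cite{MV} of the Gibbs measure of the defocusing cubic Schr\"odinger equation in action-angle variables.

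\subsection{Quasi-invariance}
The systematic study of quasi-invariant Gaussian measures for dispersive equations was initiated by Tzvetkov \cite{Tz2}. For (\ref{BO}), quasi-invariance at $2\sigma\in\mathbb N$ is a consequence of the invariant measures cited above. To our knowledge, Theorem \ref{Main2}(1) is new for all other $\sigma>0$, including the range $0<\sigma<\frac12$ of data rougher than the Gibbs measure, and Theorem \ref{Main2}(2) is new for every $\sigma>0$.

For variances $k^{-2\sigma}$, the condition $\sigma>0$ is exactly the condition that the samples lie in the phase spaces of \cite{GKT1,GT}. If $\sigma\le0$, they are almost surely outside $H^{-1/2}$. Integrability alone does not imply quasi-invariance: Coe--Tolomeo \cite{CT} showed that it fails for the cubic Szeg\H{o} equation in part of its well-posedness range.

\subsection{Lattice paths}
Szeg\H{o} paths and ribbon paths are due to Moll \cite{Moll}, as is the idea of bounding a path by the jumps it needs in order to reach its maximal height. In \cite{Moll} the moments have integer order, the potential is analytic, and a pairing of size $k$ has the weight $\hbar k$ of a commutator. Here the order is fractional, the potential is rough, and a pairing has the weight $1/w(k)$ of a covariance. Resolvent expansions of $L_u$, and bounds like Lemma \ref{StepLemma}, were used to build low regularity conservation laws by Talbut \cite{Talbut} and Killip--Laurens--Vi\c{s}an \cite{KLV}.

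\subsection{Related methods}
Identity (\ref{IBP}) is a form of the classical Kubo--Martin--Schwinger condition, which Ammari--Sohinger \cite{AS} used to characterize Gibbs measures of Hamiltonian PDEs. Estimating the truncation error of a conservation law on Gaussian data is the strategy of Tzvetkov--Visciglia \cite{TV2}. We apply it to the coordinate vector fields of $\Phi$ in place of the equation itself. The use of isoperimetry in Proposition \ref{Tails} follows the generalized Fernique theorem of Friz--Oberhauser \cite{FO}.

\end{document}
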